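# Bulk universality for β-ensembles: rough weights, varying temperature, and loop equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the local statistics of a β-ensemble at a fixed energy converge to $\mathrm{Sine}_\beta$, for every $\beta>0$, under hypotheses previously available only for $\beta=2$. The weight need only satisfy a Szegő condition near the energy. No differentiability, one-cut or non-criticality assumption is made. For potentials that are locally $C^{1,\mathrm{Dini}}$, we prove universality throughout the range $1/N\ll\beta_N\le C$, with Poisson statistics when $\beta_N\to0$. We also prove the bulk half of a conjecture of Bourgade and Huang: the loop equations characterize $\mathrm{Sine}_\beta$ for every real $\beta>0$. The proofs rest on an exact finite-$N$ identity for the phase of a randomly weighted Stieltjes transform.

## 1. Introduction

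A β-ensemble is a probability measure
$$
\mathbb P_N(d\lambda)=\frac1{Z_N}\prod_{i<j}|\lambda_i-\lambda_j|^{\beta}\prod_{j=1}^N\varpi_N(d\lambda_j)\tag{1.1}
$$
on $\mathbb R^N$, or its analogue on the circle. Put $\mu_N=\frac1N\sum_j\delta_{\lambda_j}$. We say that the *law of large numbers* (LLN) holds if $\mu_N$ converges weakly, in probability, to a deterministic probability measure $\mu$. If $\mu$ has a density $\rho$ near a point $E$, the local process at $E$ is
$$
\Xi_N=\sum_j\delta_{2\pi N\rho(E)(\lambda_j-E)} .
$$

Hardy and Lambert [HL] studied the circular ensemble with a continuous weight at $\beta\asymp1/N$. For smooth weights they found macroscopic fluctuations that interpolate between white noise and $H^{1/2}$ noise. Their motivation was the transition from Poisson to random matrix statistics. At the microscopic scale, the expected picture is that $\Xi_N$ is close to $\mathrm{Sine}_\beta$ at every temperature and for essentially every weight. This picture is our subject.

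### Earlier results

*The case $\beta=2$.* Lubinsky [Lu] proved universality for a regular measure on $[-1,1]$ at points where its density is continuous and positive. Findley [Fi] and Totik [To] weakened this to a local Szegő condition, Totik on general compact sets. Levin and Lubinsky [LL] treated varying weights. Eichinger, Lukić and Simanek [ELS] need even less if the scale is defined through the Christoffel function. All these proofs use the determinantal structure.

*General fixed $\beta$.* The limit process was constructed in [KS, VV1]. Universality is due to Bourgade, Erdős and Yau [BEY1, BEY2], Shcherbina [Sh], and Bekerman, Figalli and Guionnet [BFG]; see also [LSY]. These results need a potential that is at least $C^4$ and a globally non-critical equilibrium measure. Weaker hypotheses suffice after averaging $E$ over a macroscopic interval [LS, EHL]. Recently Bourgade and Huang [BH] showed that the loop equations characterize $\mathrm{Sine}_\beta$ for rational $\beta$, and conjectured this for all $\beta>0$.

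*Varying $\beta$.* Poisson statistics are known when $N\beta_N$ is bounded [BP, NT, La], and for a class of interactions when $\beta_N\ll N^{-1/2}$ [PPT]. Mesoscopic fluctuations at intermediate temperature were obtained in [DLP] for analytic one-cut potentials.

### New results

**Theorem 1 (rough weights).** Fix $\beta>0$. Let $\varpi_N=e^{-N\beta V/2}\varpi$, where $V$ is a Borel function and $\varpi=h\,dx+\varpi_s$ is a locally finite measure with singular part $\varpi_s$. Assume the LLN. Let $I$ be a bounded open interval such that

1. on $I$, the measure $\mu$ has a density $\rho$ with $0<c\le\rho\le C$;
2. $V(x)-V(y)=2\int\log\frac{|x-t|}{|y-t|}\,\mu(dt)$ for $x,y\in I$;
3. $\log h\in L^1(I)$.

Then $\Xi_N$ converges in distribution to $\mathrm{Sine}_\beta$ for almost every $E\in I$. More precisely, this holds at every $E\in I$ such that $0<h(E)<\infty$ and, as $\delta\to0$,
$$
\int_{E-\delta}^{E+\delta}\Big(|\rho-\rho(E)|+|h-h(E)|+\Big|\log\frac h{h(E)}\Big|\Big)dx+\varpi_s([E-\delta,E+\delta])=o(\delta).\tag{1.2}
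$$

Condition 2 is the Euler–Lagrange equation of the equilibrium measure. Here are three cases.

- Let $\varpi=dx$, and let $V$ be continuous with $V(x)/\log|x|\to\infty$. The LLN is classical [AGZ, §2.6]. Universality therefore holds at every point where the equilibrium density is continuous and positive, with no further assumption on $V$.
- Let $V=0$, and let $\varpi$ be compactly supported and regular in the sense of Stahl and Totik. Universality holds almost everywhere on any interval where $\log h$ is integrable. This is Totik's theorem for every $\beta$.
- On the circle, take any weight in the Szegő class. Then $\sum_j\delta_{N(x_j-x)}$ converges to $\mathrm{Sine}_\beta$ for almost every $x$. For the continuous positive weights of [HL], it does so for every $x$. The substitution $t=\tan(x/2)$ reduces this to Theorem 1 with $V=\log(1+t^2)$.

In the last two cases the LLN follows in the usual way from the bound $Z_N\ge \mathrm{cap}^{\beta N^2/2}e^{-o(N^2)}$, where cap is the capacity of the support. On the circle this bound is Jensen's inequality. For regular measures, integrate one variable at a time and use [ST, §3.4].

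**Theorem 2 (varying temperature).** Let $\beta=\beta_N$ be bounded, with $N\beta_N\to\infty$. Assume the LLN, and that near $E$ the measure $\mu$ has a density $\rho$ that is continuous and positive at $E$. Suppose that $\varpi_N=e^{-N\beta_NV_N/2}dx$ on some bounded open interval $I\ni E$, where $V_N\in C^1(I)$ and
$$
|V_N'(x)-V_N'(y)|\le\omega(|x-y|),\qquad \int_0^1\frac{\omega(t)}t\,dt<\infty,
$$
with $\omega$ bounded and nondecreasing. Then, for any bounded intervals $B_1,\dots,B_n$,
$$
d_{TV}\Big((\Xi_N(B_r))_{r\le n},\ (\mathrm{Sine}_{\beta_N}(B_r))_{r\le n}\Big)\to0 .
$$

Outside $I$, nothing is assumed beyond the LLN. For a fixed continuous confining potential, the LLN in this regime is proved in [GZ]. Since $\mathrm{Sine}_\beta$ tends to a Poisson process as $\beta\to0$ [AD], the limit is Poisson whenever $1/N\ll\beta_N\ll1$. Theorem 2 thus covers the whole range between the regime of [HL] and fixed temperature.

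**Theorem 3 (loop equations).** Let $\beta>0$ be real. Let
$$
s(w)=b+cw+\int\Big(\frac1{t-w}-\frac t{1+t^2}\Big)\nu(dt)
$$
be a random Nevanlinna function, where $\nu$ is a point process, possibly with multiple points. Assume that each $s(w)$ has all moments and that, for all $k\ge0$ and $w,w_1,\dots,w_k\in\mathbb C\setminus\mathbb R$,
$$
\mathbb E\Big[\Big(\tfrac{2-\beta}\beta s'(w)+s(w)^2+1\Big)\prod_js(w_j)\Big]+\frac2\beta\,\mathbb E\Big[\sum_j\partial_{w_j}\frac{s(w)-s(w_j)}{w-w_j}\prod_{l\ne j}s(w_l)\Big]=0.\tag{1.3}
$$
Then $\nu$ is $\mathrm{Sine}_\beta$, rescaled to have intensity $1/\pi$.

This is the bulk half of the conjecture in [BH]. We do not treat the edge, and we do not claim pointwise convergence of correlation functions.

### Method

We give each particle an independent Gamma weight and study the phase of the weighted Stieltjes transform on the real axis. An integration by parts shows that the joint law of the phases at several points satisfies an equation of Knizhnik–Zamolodchikov type. When the points are dilated, this equation becomes the forward equation of the diffusion that defines $\mathrm{Sine}_\beta$, up to an error controlled by the LLN. This gives Theorem 2. Theorems 1 and 3 follow by conditioning on the particles outside a large window.

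Several ingredients are borrowed.

- The Gamma weights are the spectral weights of the tridiagonal and operator models [DE, KRV, VV2].
- Formula (2.4) is the Atiyah–Hitchin Poisson bracket; see [FG].
- The comparison of generators is a form of Stein's method, which [HL] uses at the macroscopic scale.
- Step 5 of Section 3 is the Mermin–Wagner argument of Fröhlich and Pfister [FP]; see [CL] for log-gases.
- Conditioning on a window goes back to [BEY1].
- Lemma 5.1 is a variant of the Lagrange polynomial identity in [Am].

### The limit process

Let $Z$ be a complex Brownian motion with standard real and imaginary parts. Consider
$$
d\alpha_\xi=\xi\,dt+\frac2{\sqrt{\beta t}}\operatorname{Re}\big[(e^{-i\alpha_\xi}-1)\,dZ\big],\qquad 0<t\le1,\quad \alpha_\xi(0+)=0 .\tag{1.4}
$$
We use the following facts from [KS]; see also [QV, §2]. The solution is continuous and strictly increasing in $\xi\in\mathbb R$, with $\alpha_0=0$ and $\mathbb E\alpha_\xi(t)=\xi t$. If $\Theta$ is independent and uniform on $[0,2\pi)$, then
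$$
\mathrm{Sine}_\beta=\{\xi:\ \alpha_\xi(1)+\Theta\in2\pi\mathbb Z\}.
$$
The Itô isometry and the inequality $1-\cos\alpha\le|\alpha|$ give
$$
\beta\,\mathbb E\alpha_\xi(1)^2\le\beta\xi^2+8|\xi|.\tag{1.5}
$$

We write $\langle x\rangle=\sqrt{1+x^2}$ and $g[s,t]=\frac{g(s)-g(t)}{s-t}$, with $g[s,s]=g'(s)$.

## 2. An exact identity

In Sections 2 and 3 we work in the setting of Theorem 2, and write $\beta=\beta_N$, $a=\beta/2$ and $V=V_N$. Fix a compact interval $J\subset I$ with $E$ in its interior. Fix $\chi\in C_c^\infty(I)$ with $0\le\chi\le1$ and $\chi=1$ near $J$. In this section $N$ is fixed, and constants may depend on it.

Given the other particles, the density of $\lambda_j$ on $I$ is proportional to $|P|^\beta e^{-aNV}$, where $P$ is the polynomial vanishing at those particles. For polynomials of degree less than $N$, the quantity $(\int_J|P|^\beta)^{1/\beta}$ controls the $C^1$ norm on any bounded interval. Hence, on $\operatorname{supp}\chi$, this conditional density is at most
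$$
C\min\big(1,\ \min_{i\ne j}|\lambda_j-\lambda_i|^\beta\big).\tag{2.1}
$$

Let $\gamma_1,\dots,\gamma_N$ be i.i.d., independent of $\lambda$, with density proportional to $\gamma^{a-1}e^{-a\gamma}$. They have mean $1$ and variance $1/a$. Put
$$
\sigma=\frac1N\sum_j\gamma_j\delta_{\lambda_j}.
$$

For smooth $f$ supported in $\operatorname{supp}\chi$, write $f_j=f(\lambda_j)$ and define the vector field
$$
X_f=\sum_j\gamma_jf_j\,\partial_{\lambda_j}+\sum_j\gamma_jc_j\,\partial_{\gamma_j},\qquad c_j=-\gamma_jf_j'+2\sum_{k\ne j}\frac{\gamma_kf_k}{\lambda_j-\lambda_k}.
$$
Symmetrizing the double sum gives
$$
X_f\,\sigma(g)=N\iint\frac{g(s)f(t)-g(t)f(s)}{s-t}\,\sigma(ds)\sigma(dt),\tag{2.2}
$$
where the kernel is extended continuously to the diagonal.

The divergence of $X_f$ with respect to the joint law of $(\lambda,\gamma)$ is
$$
\sum_j\Big(\gamma_jf_j'+2a\sum_{k\ne j}\frac{\gamma_jf_j}{\lambda_j-\lambda_k}-aN\gamma_jf_jV'(\lambda_j)\Big)+\sum_j\big(-\gamma_jf'_j+ac_j-a\gamma_jc_j\big).
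$$
The double sum in $a\sum_jc_j$ cancels the displayed double sum. By (2.2) with $g=1$, we have $-\sum_j\gamma_jc_j=\sum_{j,k}\gamma_j\gamma_kf[\lambda_j,\lambda_k]$. So the divergence equals $aN^2D_f$, where
$$
D_f=\iint f[s,t]\,\sigma(ds)\sigma(dt)-\sigma(V'f)-\frac1N\sigma(f').
$$
Whenever integration by parts is justified,
$$
\mathbb E[X_fG]+aN^2\,\mathbb E[G\,D_f]=0.\tag{2.3}
$$
By (2.1) it is justified for $G=1$. Thus $\mathbb ED_f=0$ for smooth $f$.

We now use a singular $f$. For $x\in J$ set
$$
f_x(s)=\frac{\chi(s)}{s-x},\qquad e_x(s)=\frac{1-\chi(s)}{s-x},\qquad m(x)=\sigma(f_x).
$$
For $f=f_x$ and $g=f_y$, the kernel in (2.2) factors as
$$
(x-y)\,\frac{\chi(s)}{(s-x)(s-y)}\,\frac{\chi(t)}{(t-x)(t-y)}.
$$
Therefore
$$
X_{f_x}m(y)=N\,\frac{(m(x)-m(y))^2}{x-y},\qquad X_{f_x}m(x)=0.\tag{2.4}
$$
The divided difference of $f_x+e_x=1/(s-x)$ is $-1/((s-x)(t-x))$. Hence
$$
D_{f_x}=\frac{m'(x)}N-\big(m(x)^2+p_N(x)m(x)+q_N(x)\big),\tag{2.5}
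$$
where
$$
\begin{aligned}
p_N(x)&=2\sigma(e_x)+V'(x),\\
q_N(x)&=\sigma(e_x)^2+\iint e_x[s,t]\,d\sigma\,d\sigma+\sigma\big(\chi\,V'[\cdot,x]\big)+\frac1N\sigma\Big(\frac{\chi'}{\cdot-x}\Big).
\end{aligned}\tag{2.6}
$$

Fix parameters $p\in\mathbb R$ and $\varrho>0$. Put $Q(m)=(m+p/2)^2+\pi^2\varrho^2$, and define the phase
$$
\Psi(x)=2\pi\,\#\{j:\lambda_j<x\}+\pi+2\arctan\frac{m(x)+p/2}{\pi\varrho},\qquad x\in J.
$$
It extends smoothly, in $x$ and in $\lambda_j$, across $x=\lambda_j$. It satisfies
$$
\Psi'=\frac{2\pi\varrho\, m'}{Q(m)}\ge0,\qquad \Big\lfloor\frac{\Psi(x)}{2\pi}\Big\rfloor=\#\{j:\lambda_j\le x\}.\tag{2.7}
$$
Finally put $x(\xi)=E+\xi/(2\pi\varrho N)$ and
$$
\psi(\xi)=\Psi(x(\xi)),\qquad \varepsilon(\xi)=\frac{m^2+p_Nm+q_N}{Q(m)}\bigg|_{x=x(\xi)}-1 .
$$

**Proposition 2.1.** Let $\xi_0,\dots,\xi_n$ be distinct, with $x_r=x(\xi_r)\in J$. Let $F\in C^2(\mathbb R^{n+1})$. Write $\psi_r=\psi(\xi_r)$, and let $F_r,F_{rk}$ denote the partial derivatives of $F$ at $(\psi_0,\dots,\psi_n)$. Then
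$$
\mathbb E[F_r\,\psi'(\xi_r)]=\mathbb E[(1+\varepsilon(\xi_r))F_r]-\frac4\beta\sum_{k\ne r}\frac{\mathbb E[(1-\cos(\psi_r-\psi_k))F_{rk}]}{\xi_r-\xi_k}.\tag{2.8}
$$

*Proof.* Take $f=f_{x_r}$ and $G=F_r/Q(m_r)$, where $m_k=m(x_k)$. By (2.5),
$$
GD_f=F_r\,\big(\psi'(\xi_r)-1-\varepsilon(\xi_r)\big).
$$
Since $m_k+p/2=-\pi\varrho\cot(\psi_k/2)$,
$$
\frac{(m_r-m_k)^2}{Q(m_r)Q(m_k)}=\frac{1-\cos(\psi_r-\psi_k)}{2\pi^2\varrho^2}.
$$
Together with (2.4), this gives
$$
X_fG=2N^2\sum_{k\ne r}\frac{1-\cos(\psi_r-\psi_k)}{\xi_r-\xi_k}F_{rk}.
$$
So (2.8) is exactly (2.3). It remains to justify (2.3) for these $f$ and $G$.

First we check integrability. The function $\Psi'(x)$ is a sum of one term per particle. For $\lambda_j$ near $x$, the $j$-th term equals $-\partial_{\lambda_j}\Psi(x)$, whose integral in $\lambda_j$ is at most $2\pi$. Otherwise that term is at most $C\gamma_j$. By (2.1), $\Psi'(x)$ times any polynomial in $\gamma$ therefore has expectation bounded uniformly in $x\in J$. The variables $p_N(x)$ and $q_N(x)$ are integrable by (2.1) and the Dini condition. Since $\Psi$ is bounded, $GD_f$ is integrable and $X_fG$ is bounded.

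Next we cut off. Let $\zeta$ be smooth with values in $[0,1]$, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Put
$$
\zeta_\delta=\prod_k\prod_{i<j}\zeta\Big(\frac{(\lambda_i-x_k)^2+(\lambda_j-x_k)^2}{\delta^2}\Big).
$$
On the support of $\zeta_\delta$, at most one particle is at distance less than $\delta$ from each $x_k$. There we have
$$
|\gamma_jf_{x_k}(\lambda_j)|\le N|m_k|+\delta^{-1}\sum_i\gamma_i,\qquad |\gamma_jf'_{x_k}(\lambda_j)|\le Nm'(x_k)+C\gamma_j.
$$
Because $G$ contains the factor $1/Q(m_r)$, each term in the divergence of $\zeta_\delta GX_f$ is bounded by a polynomial in $\gamma$ times
$$
1+\sum_k\Psi'(x_k)+\sum_{i\ne j}\frac{\mathbf 1\{\lambda_j\in\operatorname{supp}\chi\}}{|\lambda_i-\lambda_j|}.
$$
Each term is therefore integrable.

For almost every value of the other variables, each component of $\zeta_\delta GX_f$ times the density is absolutely continuous in its own variable. Indeed, the double zero of $1/Q(m_r)$ at $\lambda_j=x_r$ cancels the pole of $f$. There are no boundary terms, because $\chi$ has compact support and $\gamma^ae^{-a\gamma}$ vanishes at $0$ and decays exponentially. Thus (2.3) holds for $\zeta_\delta G$.

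Finally, for small $\delta$ we have $|X_f\zeta_\delta|\le C\delta^{-2}\sum_j\gamma_j$. Here the factor $\lambda_j-x_r$ produced by differentiating the cutoff cancels the pole of $f$. Moreover $X_f\zeta_\delta$ vanishes unless two particles lie within $2\delta$ of some $x_k$. By (2.1), that event has probability $O(\delta^{2+\beta})$. So $\mathbb E|GX_f\zeta_\delta|=O(\delta^\beta)$, and we may let $\delta\to0$. ∎

By Fubini's theorem, (2.8) computes the derivative of $\mathbb EF(\psi(\xi_0),\dots,\psi(\xi_n))$ along any smooth path of distinct points. The function $F$ may also depend on the parameter of the path.

## 3. Proof of Theorem 2

Constants are now independent of $N$. We may pass to subsequences freely.

For bounded $\phi$, the variance of $\sigma(\phi)$ given $\lambda$ is at most $\|\phi\|_\infty^2/(aN)\to0$. Hence $\sigma\to\mu$ weakly in probability, and $\sigma(\mathbb R)\to1$ in $L^2$.

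The identity $\mathbb ED_\chi=0$ gives $\mathbb E\sigma(V_N'\chi)=O(1)$. Also $V_N'=V_N'(E)+O(1)$ on $I$, and $\mathbb E\sigma(\chi)\to\mu(\chi)>0$. So $V'_N$ is uniformly bounded. By Arzelà–Ascoli we may assume that $V_N'\to v$ uniformly on $I$.

Put $\Omega(t)=\omega(|t|)/|t|$ and $\bar\mu_N=\mathbb E\mu_N$.

### Step 1: a bound on the mean density

Apply (2.8) with $n=0$, $F(y)=y$, $p=0$ and $\pi\varrho=1$. For $x\in J$ it gives
$$
\mathbb E\Psi'(x)\le2N\,\mathbb E\big(1+|p_N(x)|+|q_N(x)|\big)\le N\big(C+2\,\Omega*\bar\mu_N(x)\big).
$$
Let $A(x)=N\bar\mu_N([x-\frac1N,x+\frac1N])$, so that $\int A=2$ and $A\le N$. Let $J'$ be a compact interval around $E$ in the interior of $J$. By (2.7), for $x\in J'$ and $\delta\le1$,
$$
A(x)\le C+\frac1\pi\,\Omega*A(x)\le\frac C\delta+\Big(\int_0^\delta\Omega\Big)\sup_{|y-x|\le\delta}A(y).
$$
Choose $\delta_0\le 1$ with $\int_0^{\delta_0}\Omega\le\frac14$. Put $d(x)=\min(\delta_0,\operatorname{dist}(x,\partial J'))$ and take $\delta=d(x)/2$. We obtain
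$$
\sup_{J'}(dA)\le C+\tfrac12\sup_{J'}(dA).
$$
Thus $A\le C$ in a fixed neighbourhood of $E$, and
$$
N\bar\mu_N(B)\le C(1+N|B|)\tag{3.1}
$$
for all intervals $B$ in that neighbourhood. The same bound then holds for every interval centred at $E$.

### Step 2: the error is small

From now on $\varrho=\rho(E)$. Define $p$ and $q$ by (2.6) with $(\mu,v,E)$ in place of $(\sigma,V',x)$, omitting the term with $1/N$. We claim that, for every $L$,
$$
\int_{-L}^L\mathbb E\big(|p_N(x(\xi))-p|+|q_N(x(\xi))-q|\big)\,d\xi\to0.\tag{3.2}
$$
Every term except $\sigma(\chi V'[\cdot,x])$ has a bounded continuous kernel that converges uniformly. These terms therefore converge in $L^1$.

Split the remaining term with a continuous cutoff at distance of order $\delta$ from $E$. The far part converges for the same reason. By Fubini's theorem and (3.1), the near part contributes at most $C_L\int_0^{3\delta}\Omega$. The corresponding part of $q$ obeys the same bound, since $\rho$ is bounded near $E$. Letting $\delta\to0$ proves (3.2).

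Now take $z=E+i\eta$ and let $N\to\infty$ in $\mathbb ED_{f_z}=0$. The algebra that gave (2.5) yields
$$
\mu(f_z)^2+p(z)\mu(f_z)+q(z)=0,
$$
where $p(z)=2\mu(e_z)+v(E)$ and
$$
q(z)=\mu(e_z)^2+\iint e_z[s,t]\,d\mu\,d\mu+\int\chi(s)\frac{v(s)-v(E)}{s-z}\,\mu(ds).
$$
As $\eta\downarrow0$, dominated convergence gives $p(z)\to p$ and $q(z)\to q$, while $\operatorname{Im}\mu(f_z)\to\pi\varrho$. So $\mu(f_z)+p(z)/2$ has imaginary part tending to $\pi\varrho>0$, and its square tends to the real number $p^2/4-q$. This forces $q-p^2/4=\pi^2\varrho^2$.

With these values of $p$ and $\varrho$ we have $Q(m)=m^2+pm+q$. Hence $|\varepsilon|\le C(|p_N-p|+|q_N-q|)$, and
$$
\epsilon_N(L):=\int_{-L}^L\mathbb E|\varepsilon(\xi)|\,d\xi\to0\qquad\text{for every }L.\tag{3.3}
$$

### Step 3: translations and dilations

Let $\xi=(\xi_0,\dots,\xi_n)$ have distinct entries, with $\xi_0=0$. Let $\tau\in[0,2\pi]$ and $L\ge2\pi+\max_r|\xi_r|$. We apply $\psi$ and add scalars coordinatewise. If $F$ is bounded and $\ell$-Lipschitz in each variable, we claim that
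$$
\big|\mathbb EF(\psi(\xi+\tau))-\mathbb EF(\psi(\xi)+\tau)\big|\le(n+1)\,\ell\,\epsilon_N(L),\tag{3.4}
$$
$$
\big|\mathbb EF\big((\psi(\xi_r)-\psi(0))_{r\ge1}\big)-\mathbb EF\big((\alpha_{\xi_r}(1))_{r\ge1}\big)\big|\le n\,\ell\,\epsilon_N(L).\tag{3.5}
$$
Here $F$ has $n+1$ variables in (3.4) and $n$ variables in (3.5). By mollification we may take $F$ smooth with bounded derivatives.

For (3.4), differentiate $\mathbb EF(\psi(\xi+t)+\tau-t)$ in $t\in[0,\tau]$. The second-order terms of (2.8) cancel by antisymmetry in $r$ and $k$. What remains is $\sum_r\mathbb E[\varepsilon(\xi_r+t)F_r]$, and (3.4) follows.

For (3.5), let $u(t,\alpha)$ be the expectation of $F$ at time $1$ for the system (1.4) with parameters $\xi_1,\dots,\xi_n$, started from $\alpha\in\mathbb R^n$ at time $t>0$. The coefficients are smooth, with bounded derivatives away from $t=0$. So $u$ is smooth and
$$
\partial_tu+\sum_r\xi_ru_r+\frac2{\beta t}\sum_{r,k\ge1}\big(1+\cos(\alpha_r-\alpha_k)-\cos\alpha_r-\cos\alpha_k\big)u_{rk}=0.\tag{3.6}
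$$
Each coordinate solves its own scalar equation. Two solutions of that equation do not cross, and their difference is a martingale. Therefore $|u_r|\le\ell$, uniformly in $t$ and $\beta$.

Put $U(t,y)=u(t,y_1-y_0,\dots,y_n-y_0)$ and differentiate $\mathbb EU(t,\psi(t\xi))$. Since $\frac{\xi_r}{\xi_r-\xi_k}+\frac{\xi_k}{\xi_k-\xi_r}=1$, the second-order terms of (2.8) add up to
$$
-\frac2{\beta t}\sum_{r,k\ge0}(1-\cos(y_r-y_k))\,U_{rk}.
$$
Substituting $U_{0k}=-\sum_{r\ge1}u_{rk}$ turns this into exactly the second-order term of (3.6). Hence
$$
\frac d{dt}\mathbb EU(t,\psi(t\xi))=\sum_{r\ge1}\xi_r\,\mathbb E[\varepsilon(t\xi_r)\,u_r].
$$
Integrate over $[s,1]$ and let $s\downarrow0$ with $N$ fixed. Both $\psi(s\xi_r)-\psi(0)$ and $\alpha_{\xi_r}(s)$ tend to $0$. The function $u$ is bounded and uniformly Lipschitz in $\alpha$, and $\mathbb Eu(s,\alpha(s))=\mathbb EF(\alpha(1))$. This proves (3.5).

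### Step 4: averaging over one spacing

For $\mathcal A\subset\mathbb Z^n$, let $H(y)$ be the indicator of
$$
\big(\lfloor y_r/2\pi\rfloor-\lfloor y_0/2\pi\rfloor\big)_{r\ge1}\in\mathcal A .
$$
By (2.7), $H(\psi(\xi))$ is the indicator of an arbitrary event for the counts of $\Xi_N$ between the points $\xi_r$. Let $\pi_\beta(\mathcal A)$ be the probability of the same event for $\mathrm{Sine}_\beta$.

For $\delta\le2\pi$ put $H_\delta(y)=\delta^{-1}\int_0^\delta H(y+\theta)\,d\theta$. This function is $\delta^{-1}$-Lipschitz in each variable. For $\delta\le1$ we have $|H-H_\delta|\le\sum_r\phi_\delta(y_r)$, for a $2\pi$-periodic, $\delta^{-1}$-Lipschitz function $\phi_\delta$ with mean at most $\delta$.

Apply (3.4) to $H_\delta$ and to $\phi_\delta$, and average over $\tau$. The average of $H_\delta(y+\tau)$ is $H_{2\pi}(y)$. This depends only on the differences $y_r-y_0$, so (3.5) applies to it. We obtain, uniformly in $\mathcal A$,
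$$
\frac1{2\pi}\int_0^{2\pi}\mathbb EH(\psi(\xi+\tau))\,d\tau=\pi_\beta(\mathcal A)+O\big(\delta+\epsilon_N(L)/\delta\big).\tag{3.7}
$$

### Step 5: removing the average

We show that, for fixed $\theta\in[0,\pi]$ and $L\ge1$, the restrictions to $[-L,L]$ of the translates $\Xi_N+\theta$ and $\Xi_N-\theta$ are asymptotically equal in total variation. Taking $\theta=\tau/2$, the integrand in (3.7) is then asymptotically equal to its value at $\tau=0$, uniformly in $\mathcal A$. The theorem follows by dominated convergence.

For a large integer $K$ let
$$
g(\xi)=\theta\Big(1-\frac1K\log_2^+\frac{|\xi|}L\Big)_+ ,
$$
so that $|g'|\le\frac12$. Let $\hat\lambda_j$ be the points of $\Xi_N$. Consider the laws of the two configurations $((\mathrm{id}\pm g)^{-1}\hat\lambda_j)_j$. On $[-L,L]$ these configurations are $\Xi_N\mp\theta$.

By a change of variables, the Hellinger affinity of the two laws is $\mathbb Ee^{-\mathcal W}$, where
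$$
\begin{aligned}
\mathcal W={}&-a\sum_{i<j}\log\big(1-g[\hat\lambda_i,\hat\lambda_j]^2\big)-\frac12\sum_j\log\big(1-g'(\hat\lambda_j)^2\big)\\
&+\frac{aN}2\sum_j\big(V(\lambda_j+\tilde g_j)+V(\lambda_j-\tilde g_j)-2V(\lambda_j)\big).
\end{aligned}
$$
Here $\tilde g_j=g(\hat\lambda_j)/(2\pi\varrho N)$, and the last sum runs over the $j$ with $\tilde g_j\neq0$.

Put $Y_k=2^{-k}\,\Xi_N([-2^kL,2^kL])$. By (3.1), $\mathbb EY_k\le C$ for all $k$. The third term of $\mathcal W$ is at most $C\omega(C/N)2^KY_K$, which tends to $0$ in $L^1$. The second has mean at most $C/K^2$.

For the first term, use the shells $\{2^{k-1}L<|\xi|\le2^kL\}$ for $k\ge1$, and $[-L,L]$ for $k=0$. For points in shells $k\le l$,
$$
|g[\xi,\xi']|\le \frac{C(1+l-k)}{K\,2^{l}},
$$
and $g[\xi,\xi']=0$ if $k>K$. The first term is therefore at most
$$
\frac{C\beta}{K^2}\sum_{k\le K}\sum_{l\ge k}2^{-(l-k)/2}Y_kY_l\le\frac{C\beta}{K^2}\sum_{k\le K}Y_k^2+\frac{C\beta}{K^2}\Big(\sum_{l>K}2^{-(l-K)/2}Y_l\Big)^2 .
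$$
The last sum over $l$ has bounded mean. Also $2^kY_k\le1+(\psi(2^kL)-\psi(-2^kL))/2\pi$. So (3.5) and (1.5) give
$$
\limsup_N\mathbb E\min(1,\beta K^{-2}Y_k^2)\le C/K^2 .
$$
Altogether, $\limsup_N\mathbb E\min(1,\mathcal W_+)\le C/K$. The affinity is thus asymptotically at least $1-C/K$, and the total variation distance is asymptotically at most $C/\sqrt K$. Let $K\to\infty$. ∎

## 4. A criterion by conditioning

From now on $\beta$ is fixed. Let $\nu$ be a configuration and $R>0$. A *log-gas law in the window* $(-R,R)$ is a law on $(-R,R)^n$ with density proportional to
$$
\prod_{i<j}|\xi_i-\xi_j|^\beta\prod_je^{-\beta W(\xi_j)},\qquad\text{where}\quad W''(\xi)=\int_{|t|\ge R}\frac{\nu(dt)}{(t-\xi)^2}.\tag{4.1}
$$
The linear part of $W$ is arbitrary.

**Proposition 4.1.** Let $\nu_N$ be point processes, $\varrho>0$ and $R_N\to\infty$. Let $\mathcal G_N$ be a σ-field that determines $\nu_N$ outside $(-R_N,R_N)$ and the number $n$ of points inside. Assume:

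(a) for each $z$ with $\operatorname{Im}z>0$, $\ \int\operatorname{Im}\frac1{t-R_Nz}\,\nu_N(dt)\to\pi\varrho$ in probability;

(b) the total variation distance between the conditional law of the inside points given $\mathcal G_N$ and some $\mathcal G_N$-measurable law (4.1) tends to $0$ in probability.

Then $\nu_N$, dilated by $2\pi\varrho$, converges in distribution to $\mathrm{Sine}_\beta$.

*Proof.* By (a), the measure $R_N^{-1}\sum_{\xi\in\nu_N}\delta_{\xi/R_N}$ converges vaguely in probability to $\varrho\,ds$. So $n/R_N\to2\varrho$, and the empirical measure of the rescaled inside points $s_j=\xi_j/R_N$ tends to the uniform law on $(-1,1)$.

Under (4.1), the $s_j$ form a β-ensemble of $n$ particles with potential $V(s)=\frac2nW(R_Ns)$. For $|s|\le\frac12$,
$$
0\le V''(s)\le\frac{16R_N}n\int\frac{R_N}{t^2+R_N^2}\,\nu_N(dt).
$$
By (a), the right side converges in probability to a constant.

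Realize all the processes on one probability space. Every subsequence has a further subsequence along which, almost surely, the following hold:

- $n/R_N\to2\varrho$;
- $V''$ stays bounded on $[-\frac12,\frac12]$;
- the distance in (b) tends to $0$;
- the conditional laws satisfy the LLN.

Theorem 2 then applies to the laws (4.1), with $E=0$ and $\rho=\frac12$. It shows that $\sum_j\delta_{\pi ns_j}$ converges to $\mathrm{Sine}_\beta$, conditionally and hence unconditionally. Finally, $\pi ns_j=(1+o(1))\,2\pi\varrho\,\xi_j$. ∎

**Remark.** Take $\nu_N=\nu$. It follows that any solution of the canonical DLR equations of [DHLM] with asymptotic density $\varrho$ on both half-lines is a rescaled $\mathrm{Sine}_\beta$. Uniqueness theorems for these equations were recently proved in [As, CL].

## 5. Proof of Theorem 1

We verify the hypotheses of Proposition 4.1 without differentiating the weight.

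### Notation

Normalize $E=0$ and $h(0)=1$, and put $\varrho=\rho(0)$. Let $\xi_j=N\lambda_j$ and $\nu_N=\sum_j\delta_{\xi_j}$. Let $\tilde\mu$ and $\tilde\varpi$ be $N$ times the images of $\mu$ and $\varpi$ under $x\mapsto Nx$. Their densities are $\tilde\rho(x)=\rho(x/N)$ and $\tilde h(x)=h(x/N)$.

Fix $\delta$ with $[-3\delta,3\delta]\subset I$, and put $M=\delta N$. By (1.2) and a dyadic decomposition,
$$
\int_{-2M}^{2M}\langle x\rangle^{-2}\Big(|\tilde\varpi-\mathrm{Leb}|(dx)+|\log\tilde h|\,dx+|\tilde\rho-\varrho|\,dx\Big)\to0.\tag{5.1}
$$

For $z=x+iy$ define
$$
P(z)=\prod_j\frac{z-\xi_j}{|iN-\xi_j|},\qquad U(z)=\int\log\frac{|z-t|}{|iN-t|}\,\tilde\mu(dt),\qquad\Phi=\log|P|-U.
$$
Since $\rho$ is bounded on $I$, we have $0\le\partial_yU\le C$ for $|x|\le2M$ and $y>0$. Hence
$$
y\mapsto\Phi(x+iy)+Cy\quad\text{is nondecreasing on }[0,\infty)\text{ for }|x|\le2M.\tag{5.2}
$$
This remains true if some factors are removed from $P$.

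Put $\Phi_j(z)=\Phi(z)-\log|z-\xi_j|$. It depends on $\xi_j$ only through an additive constant. By condition 2 of the theorem, the conditional law of $\xi_j$ given the other points is proportional to $e^{\beta\Phi_j}\tilde\varpi$ on $[-2M,2M]$. Define
$$
S=1+\sum_j\langle\xi_j\rangle^{-2},\qquad \mathcal Z=\sum_{|\xi_j|\le2M}\langle\xi_j\rangle^{-2}\int_{-2M}^{2M}e^{\beta(\Phi_j(x)-\Phi_j(\xi_j))}\langle x\rangle^{-2}\,\tilde\varpi(dx).
$$

### A local law

**Lemma 5.1.** $\mathbb E[\mathcal Z/S]\le C$.

*Proof.* Let $\mathcal Z_j$ be the $j$-th term of $\mathcal Z$. Let $\mathbb E_j$ denote expectation over $\xi_j$ given the other points. Exchanging the roles of $x$ and $\xi_j$ gives
$$
\mathbb E_j\mathcal Z_j\le\Big(\int_{-2M}^{2M}\langle x\rangle^{-2}\tilde\varpi(dx)\Big)\,\mathbb E_j\langle\xi_j\rangle^{-2}\le C\,\mathbb E_j\langle\xi_j\rangle^{-2}.
$$
The variable $S_j=S-\langle\xi_j\rangle^{-2}$ does not depend on $\xi_j$, and $S/2\le S_j\le S$. Hence
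$$
\mathbb E[\mathcal Z/S]\le\sum_j\mathbb E[\mathcal Z_j/S_j]\le 2C\,\mathbb E\sum_j\frac{\langle\xi_j\rangle^{-2}}S\le2C.\qquad∎
$$

The rest of the local law is deterministic.

**Lemma 5.2.** For each $T\ge1$ there is a constant $C_T$ with the following property. Consider a sequence of configurations of distinct points with $N\to\infty$, $\mu_N\to\mu$ and $\mathcal Z\le TS$. Define $\kappa$ by
$$
e^{\beta\kappa}=\int_{-2M}^{2M}e^{\beta\Phi(x)}\langle x\rangle^{-2-\beta}\,\tilde\varpi(dx).
$$
Then, for each compact $\mathcal K\subset\{y\ge1\}$ and all large $N$,
$$
S\le C_T\qquad\text{and}\qquad|\Phi(z)-\kappa|\le C_T\log(2+|z|)\ \text{ on }\mathcal K.\tag{5.3}
$$

*Proof. Global bounds.* Weak convergence gives $\Phi(Nz)/N\to0$ locally uniformly off the real axis. It also gives $\int_{sM}^{s'M}\Phi(x)\,dx=o(N^2)$ for fixed $s<s'$. In both cases the kernel tested against $\mu_N-\mu$ is bounded and continuous. There are three consequences.

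- By (5.2), $\Phi\le o(N)$ uniformly on $|z|\le2M$.
- We have $\kappa=o(N)$. The upper bound follows from the previous point. The lower bound follows from Jensen's inequality and $\log h\in L^1(I)$.
- There are points $x_\pm$ with $\pm x_\pm\in[M/2,M]$ and $\Phi(x_\pm)\ge-o(N)$. By (5.2) and the convergence off the axis, $\Phi\ge-o(N)$ on the whole boundary of the rectangle $\mathcal R=[x_-,x_+]\times[-M,M]$.

*Upper bound.* The function $\phi=e^{\beta(\Phi-\kappa)}\langle x\rangle^{-2-\beta}\tilde h$ has integral at most $1$ on $[-2M,2M]$. Almost everywhere on that interval,
$$
\beta(\Phi-\kappa)_+\le\phi+(2+\beta)\log\langle x\rangle+|\log\tilde h|.
$$
The function $(\Phi-\kappa)_+$ is subharmonic in the upper half of the disc $|z|<2M$ and continuous on its closure. Seen from $z\in\mathcal K$, the arc has harmonic measure $O(1/N)$, so it contributes $o(1)$. On the diameter, harmonic measure is dominated by the Poisson kernel of the half-plane. By (5.1),
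$$
\beta(\Phi(z)-\kappa)\le\frac1\pi+(2+\beta)\log|z+i|+o(1)\qquad\text{on }\mathcal K.\tag{5.4}
$$

*A comparison function.* There is an absolute constant $C_0$ such that
$$
\int_{\mathbb R}\Big|\frac1{z-t}-\frac1{i-t}\Big|\,dt\le C_0\log(2+|z|)\qquad\text{for }|y|\ge1.
$$
Put $k=C_0+3+2/\beta$ and $A=1+2k/(\pi c)$, where $c$ is the lower bound on $\rho$. For $0<\epsilon\le\pi c/2$, let
$$
u(z)=U(z)-k\log\big|x+i(|y|+A)\big|-\epsilon\Big(|y|+\frac{x^2-y^2}{2M}\Big).
$$
In the disc $|z|<2M$, the distribution $\Delta u/2\pi$ is a measure $\tau$ on the real diameter, with density
$$
\tilde\rho(x)-\frac{kA}{\pi(x^2+A^2)}-\frac\epsilon\pi\ \in[0,C].
$$
Let $F(t)=\tau((-2M,t])$ and $D=\lfloor F\rfloor-F$, so that $|D|\le1$. Define
$$
w(z)=\int\log|z-t|\,dD(t)-D(2M)\log|z-2M|+\text{const},\qquad w(i)=0.
$$
In the disc, $\Delta(u+w)/2\pi=d\lfloor F\rfloor$ is a sum of unit masses. Hence $u+w=\log|\Lambda|$ for a function $\Lambda$ holomorphic in the disc.

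For nonreal $z$, integration by parts gives
$$
w(z)=\operatorname{Re}\int_{-2M}^{2M}D(t)\Big(\frac1{z-t}-\frac1{i-t}\Big)dt.
$$
So $|w(z)|\le C_0\log(2+|z|)$ when $|y|\ge1$. As in (5.2), $w(x+iy)\le w(x+i)+C$ when $|y|\le1$ and $|x|\le M$. Consequently:

- $|\Lambda(x)|\le Ce^{U(x)}\langle x\rangle^{-3-2/\beta}$ for real $x$ with $|x|\le M$;
- $\log|\Lambda/P|\le-\epsilon M/8+o(N)$ on $\partial\mathcal R$;
- $\log|\Lambda(z)|\ge U(z)-C\log(2+|z|)$ on $\mathcal K$, if $\epsilon$ is small enough in terms of $\mathcal K$.

The second bound uses $|y|+\frac{x^2-y^2}{2M}\ge M/8$ on $\partial\mathcal R$. The constants $C$ depend neither on $\epsilon$ nor on $\mathcal K$.

*Lower bound.* Since $|x-\xi_j|\le\langle x\rangle\langle\xi_j\rangle$, the definitions of $\mathcal Z$ and $\kappa$ give, for $|\xi_j|\le2M$,
$$
|P'(\xi_j)|\,e^{-U(\xi_j)}=e^{\Phi_j(\xi_j)}\ge e^\kappa\mathcal Z^{-1/\beta}\langle\xi_j\rangle^{-1-2/\beta}.
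$$
For $z\in\mathcal K$, the residue theorem gives
$$
\frac{\Lambda(z)}{P(z)}=\sum_{\xi_j\in\mathcal R}\frac{\Lambda(\xi_j)}{P'(\xi_j)(z-\xi_j)}+\frac1{2\pi i}\oint_{\partial\mathcal R}\frac{\Lambda(\zeta)}{P(\zeta)}\frac{d\zeta}{\zeta-z}.
$$
The sum has modulus at most $Ce^{-\kappa}\mathcal Z^{1/\beta}S$. The integral is exponentially small in $N$, so its modulus is at most $e^{-\kappa}$ for large $N$. This bounds $|P(z)|$ from below. Combining with (5.4) and $\mathcal Z\le TS$, we get
$$
|\Phi(z)-\kappa|\le C\log(2TS)+C\log(2+|z|)\qquad\text{on }\mathcal K.
$$

We may assume that $\mathcal K$ contains the disc $|z-2i|\le1$. The gradient estimate for harmonic functions then gives
$$
\sum_j\frac2{\xi_j^2+4}=\partial_y\Phi(2i)+\partial_yU(2i)\le C\log(2TS).
$$
So $S\le C\log(2TS)$. This forces $S\le C_T$, and (5.3) follows. ∎

### Conclusion

By Skorokhod's representation we may assume that $\mu_N\to\mu$ almost surely. Apply Lemma 5.2 along those $N$ for which $\mathcal Z\le TS$. With Lemma 5.1 we get, for each $\mathcal K$,
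$$
\limsup_N\mathbb P\big(\text{(5.3) fails}\big)\le C/T.\tag{5.5}
$$

*Hypothesis (a).* Fix $z$ in the upper half-plane and a large $R$. We have
$$
\int\operatorname{Im}\frac1{t-Rz}\,\nu_N(dt)=(\partial_yU)(Rz)+(\partial_y\Phi)(Rz).
$$
By (5.1), the first term tends to $\pi\varrho$ as $N\to\infty$. If (5.3) holds on the disc of radius $R\operatorname{Im}z/2$ about $Rz$, the second term has modulus at most $C_{T,z}(\log R)/R$. So the left side tends to $\pi\varrho$ in probability as $N\to\infty$ and then $R\to\infty$, locally uniformly in $z$.

*Hypothesis (b).* Fix $R\ge1$ and condition on the points outside $(-R,R)$. Put
$$
\Phi_{\rm out}=\Phi-\sum_{|\xi_j|<R}\log|\cdot-\xi_j|.
$$
Up to an additive constant, this function is determined by the outside points. The conditional law of the $n$ inside points is proportional to $\Gamma\,\tilde\varpi^{\otimes n}$, where
$$
\Gamma(t_1,\dots,t_n)=\prod_{i<j}|t_i-t_j|^\beta\prod_je^{\beta\Phi_{\rm out}(t_j)}.
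$$

We have $n\le\langle R\rangle^2S$. By (5.2), $\Phi_{\rm out}(x)\le\Phi(x+i)+C$ for $|x|\le R$. Comparing the factors of $P$ at $x$ and at $x+i$ gives $\Phi_{\rm out}(x)\ge\Phi(x+i)-C_RS$ for $|x|\le R/2$.

By (5.5), both $n$ and the ratio $\sup\Gamma/\int\Gamma\,dt$, taken over $(-R,R)^n$, are therefore tight. By (5.1), $\tilde\varpi$ tends to Lebesgue measure in total variation on $(-R,R)$. So replacing $\tilde\varpi$ by Lebesgue measure changes the conditional law by a total variation distance that tends to $0$ in probability.

It remains to identify $W$. For real $x$,
$$
U(x)-U(0)-x\,\partial_xU(i)=\int\Big(\log\Big|1-\frac xt\Big|+\frac{xt}{1+t^2}\Big)\tilde\mu(dt).
$$
Uniformly in $|x|\le R$, the integrand is bounded in $L^2(dt)$ and is $O_R(t^{-2})$ at infinity. Its Lebesgue integral is zero. By (5.1) and the boundedness of $\rho$, the right side tends to $0$ uniformly in $|x|\le R$.

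So $U$ is affine on the window up to $o(1)$. Hence $-\Phi_{\rm out}=W+o(1)$ uniformly there, with $W$ as in (4.1). As $n$ is tight, (b) holds for each fixed $R$.

If $R_N\to\infty$ slowly enough, both (a) and (b) hold. Proposition 4.1 completes the proof. ∎

## 6. Proof of Theorem 3

We verify Proposition 4.1 with $\nu_N=\nu$ and $\varrho=1/\pi$. Let $\mathcal X_w$ be the derivation on polynomials in the values of $s$ defined by
$$
\mathcal X_ws(w')=\partial_{w'}\frac{s(w)-s(w')}{w-w'}=\int\frac{\nu(dt)}{(t-w)(t-w')^2}.
$$
Then (1.3) says that, for every such polynomial $G$,
$$
\mathbb E\Big[\Big(\tfrac{2-\beta}\beta s'(w)+s(w)^2+1\Big)G\Big]+\frac2\beta\,\mathbb E[\mathcal X_wG]=0.\tag{6.1}
$$

**Step 1: concentration.** Estimates of this kind appear in [BH]; we include the short argument. Let $\eta=\operatorname{Im}w>0$, $s=s(w)$ and $\bar s=s(\bar w)$. Then $|s'|\le|s|/\eta$ and $|\mathcal X_ws|,|\mathcal X_w\bar s|\le|s|/\eta^2$.

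Take $G=s^{q-2}\bar s^{\,q}$ with $q\ge2$. By Hölder's inequality, $y=\|s\|_{L^{2q}}$ satisfies $y^2\le1+Cy/\eta+Cq/\eta^2$. Hence
$$
\|s(w)\|_{L^{2q}}\le C(1+\sqrt q/\eta).\tag{6.2}
$$
In particular, $b=\operatorname{Re}s(i)$ has Gaussian tails, and so does $\nu(g)$ for each $g\in C_c^\infty(\mathbb R)$.

Next take $G=\bar s^2+1$. Since $|s+i|\ge1$, we get
$$
\mathbb E|s-i|^2\le\mathbb E|s^2+1|^2\le C/\eta\qquad\text{for }\eta\ge1.
$$
So $c=0$ almost surely, and hypothesis (a) holds.

**Step 2: localization.** For $f\in C_c^\infty(\mathbb R)$, let $\tilde f$ be a compactly supported almost analytic extension, and put $\theta_f=\pi^{-1}\bar\partial\tilde f\,d^2w$. The density of $\theta_f$ vanishes to infinite order on $\mathbb R$. If $H$ is holomorphic near the support of $\tilde f$, then
$$
\int H\,d\theta_f=0,\qquad\int\frac{H(w)}{t-w}\,\theta_f(dw)=f(t)H(t).
$$
In particular $\int s\,d\theta_g=\nu(g)$.

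Fix $R$, and let $\xi_1,\dots,\xi_n$ be the points of $\nu$ in $(-R,R)$. Put $s_{\rm out}(w)=s(w)-\sum_j(\xi_j-w)^{-1}$. Let $f\in C_c^\infty(-R,R)$, with $\tilde f$ supported in $|\operatorname{Re}w|<R$.

Integrate (6.1) against $\theta_f$ in $w$, and against measures $\theta_g$ in any of the other spectral variables. The bound (6.2) justifies the use of Fubini's theorem. For every polynomial $G$ in $b$ and the variables $\nu(g)$, we obtain
$$
\mathbb E\Big[Y_fG+G\Big(\sum_jf'(\xi_j)+\beta\sum_{i<j}f[\xi_i,\xi_j]-\beta\sum_jf(\xi_j)s_{\rm out}(\xi_j)\Big)\Big]=0.\tag{6.3}
$$
Here $Y_f$ is the derivation with $Y_f\nu(g)=\nu(fg')$ and $Y_fb=\nu\big(f\,\partial_t\frac t{1+t^2}\big)$.

Let $\mathcal G$ be generated by $n$ and $s_{\rm out}$. The derivation $Y_f$ annihilates every $\nu(g)$ with $fg'=0$. It also annihilates $b-\nu(g_1)$ if $g_1(t)=t/(1+t^2)$ on $[-R,R]$. These variables generate a σ-field containing $\mathcal G$. Since they have Gaussian tails, polynomials in them are dense in $L^2$ of that σ-field. So (6.3) holds conditionally on $\mathcal G$.

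**Step 3: the conditional law.** Let $\Pi$ be the symmetrized conditional law of $\xi=(\xi_1,\dots,\xi_n)$. Choose functions $g$ equal to $t^k$ on $[-R,R]$, and a countable dense family of $f$. Almost surely, (6.3) then holds under $\Pi$ for all $f\in C_c^\infty(-R,R)$ and all symmetric polynomials $G(\xi)$.

Let $F(t,\xi)$ be smooth on $[-R,R]^{n+1}$, symmetric in $\xi$, and zero for $t$ near $\pm R$. It is a $C^1$ limit of sums of products $f(t)G(\xi)$, with the $f$ supported in a fixed compact subset of $(-R,R)$. Hence
$$
\int\Big(\sum_j\frac{\partial}{\partial\xi_j}\big(F(\xi_j,\xi)\big)+\beta\sum_{i<j}F(\cdot,\xi)[\xi_i,\xi_j]-\beta\sum_jF(\xi_j,\xi)\,s_{\rm out}(\xi_j)\Big)d\Pi=0.\tag{6.4}
$$

We first exclude multiple points. Take
$$
F(t,\xi)=f(t)\sum_k\epsilon\,\zeta\Big(\frac{t-\xi_k}\epsilon\Big),
$$
where $f\ge0$, $\zeta\in C_c^\infty$, $\zeta(0)=0$ and $\zeta'(0)=1$. Let $k_j$ be the multiplicity of $\xi_j$. As $\epsilon\to0$, the integrand in (6.4) converges boundedly to
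$$
\sum_jf(\xi_j)(k_j-1)\big(1+\beta k_j/2\big).
$$
So the points are distinct almost surely.

Now let $(v_j)$ be a smooth vector field with compact support in the chamber $\{-R<\xi_1<\dots<\xi_n<R\}$. Let $\zeta_0$ be a sufficiently narrow bump with $\zeta_0(0)=1$. The symmetric extension of $F(t,\xi)=\sum_jv_j(\xi)\zeta_0(t-\xi_j)$ is admissible in (6.4), and $F(\xi_j,\xi)=v_j(\xi)$ on the chamber.

Let $\Gamma$ be the density (4.1) with $W'=s_{\rm out}$. This $W$ has the required second derivative because $c=0$. Equation (6.4) now reads
$$
\int\frac{\operatorname{div}(\Gamma v)}{\Gamma}\,d\Pi=0.
$$
So $\Gamma^{-1}\Pi$ has zero distributional gradient on the chamber, which is connected. Thus $\Pi$ is proportional to $\Gamma\,d\xi$.

Hypothesis (b) therefore holds exactly for every $R$, and Proposition 4.1 proves the theorem. ∎
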